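\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\kl}{kl}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\title{Counting Knapsack Solutions in Near-Linear Time\\ with Resampling Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The knapsack counting problem asks how many subsets of $n$ items fit within a given capacity.
It is a standard test problem for approximate counting.
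An algorithm of Feng and Jin reaches relative error $\eps$ in time $\Ot(n^{3/2}\eps^{-2})$,
which leaves open whether the dependence on $n$ can be made linear.
This paper gives a randomized algorithm with running time $\Ot(n+\eps^{-2})$.
The bound is optimal up to logarithmic factors for $n^{-1/2}\le\eps\le 1/4$.
The algorithm merges particle ensembles through sparse resampling matrices
whose row sums and column sums are both exact.
\end{abstract}

\section{Introduction}

Knapsack counting has guided the development of approximate counting for more than thirty years.
Given positive integer sizes $a_1,\dots,a_n$ and an integer capacity $T$, the problem is to find
\[
Z=|\Omega|,\qquad \Omega=\{x\in\{0,1\}^n: a\cdot x\le T\}.
\]
Exact computation is \#P-hard, so the aim is an estimate with relative error $\eps$.
Dyer et al.\ \cite{dfkkpv} gave a subexponential algorithm in 1993.
Morris and Sinclair \cite{ms} obtained polynomial time by proving that a random walk on $\Omega$ mixes rapidly.
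Dyer \cite{dyer} then combined dynamic programming with rejection sampling to reach time $\Ot(n^{5/2}+n^2\eps^{-2})$.
Throughout, $\Ot$ hides powers of $\log(n/\eps)$.
Deterministic algorithms followed, with running times $\Ot(n^3\eps^{-1})$ \cite{gkmsvv} and $\Ot(n^{5/2}\eps^{-3/2})$ \cite{gmw}.

Feng and Jin \cite{fj} were the first to go below quadratic time, with a randomized algorithm that takes time $\Ot(n^{3/2}\eps^{-2})$.
To the author's knowledge, this is the best previous dependence on $n$.
The question left open is whether near-linear time is possible.
This paper answers the question affirmatively.
It also separates the cost of the input from the cost of the accuracy: the running time is
\[
\Ot(n+\eps^{-2}).
\]
For small $\eps$, this is less than the time needed to write down $\eps^{-2}$ points of $\{0,1\}^n$.

The starting point is Webber's description of resampling in Sequential Monte Carlo \cite{webber}.
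There, a resampling scheme is a nonnegative matrix whose row sums are the old particle weights and whose column sums are the new ones.
Stratified resampling \cite{kitagawa} has a staircase matrix with few nonzero entries,
and averaging its columns gives the rank-one matrix of multinomial resampling.

The first task of this paper is to turn these matrices into a way of multiplying distributions.
Section \ref{framework} pairs the columns of two staircase matrices at random.
The outcome is a sparse matrix that has exactly the right row and column sums and whose expectation is the rank-one product.
All of its nonzero entries are kept as particles.
Repeating the operation along a random binary tree yields an unbiased estimate of $Z$.

The second task is to bound the error.
Section \ref{analysis} shows that exact row and column sums remove all error due to individual items.
Only interactions between items remain, and a given pair of items seldom meets near the leaves of a random tree.
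The many small nodes of the tree can therefore use very few particles.
Section \ref{analysis} also bounds the interactions for every knapsack instance.
The remaining proofs and the implementation details are collected in an appendix after the conclusion.

\section{Matrix merging framework}\label{framework}

This section describes the algorithm and states the results.
Section \ref{merging} defines the merging operation.
Section \ref{proposal} constructs the distribution that the particles follow.
Section \ref{overview} assembles the algorithm, and Section \ref{results} gives its guarantees.

Items larger than $T$ can be discarded and the rest can be sorted.
Thus, assume $a_1\le\dots\le a_n\le T$, $n\ge2$ and $0<\eps<1$.
Running times count two kinds of operations at unit cost.
The first is addition, subtraction or comparison of integers of size $O(nT)$.
The second is an operation on words of $O(\log(n/\eps))$ bits, including drawing a random word.
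The main text treats weights as real numbers, and Section \ref{precision} accounts for rounding.
Logarithms are natural unless a base is shown.

\subsection{Merging with resampling matrices}\label{merging}

An \emph{ensemble} on a set of items $I$ is a map $\xi$ from $M$ \emph{slots} $\{0,\dots,M-1\}$ to $\{0,1\}^I$.
It represents the probability measure $\frac1M\sum_s\delta_{\xi(s)}$.
An ensemble is stored as a list of \emph{particles}, each of which is an interval of slots where $\xi$ is constant.

Suppose $k$ divides $M$, and cut the slots into $k$ consecutive strata of length $M/k$.
Write $(j,z)$ for the slot at offset $z$ in stratum $j$.
Count the slots that each particle shares with each stratum.
Up to scaling, these counts form the stratified resampling matrix of \cite{webber} with $k$ columns.

\begin{definition}[Merging with $k$ columns]\label{def:merge}
Let $\xi$ and $\xi'$ be ensembles on disjoint sets of items.
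\begin{enumerate}
\item Pairing: Draw a uniform permutation $\sigma$ of the $k$ strata.
\item Shifting: Independently draw uniform shifts $\tau_j\in\{0,\dots,M/k-1\}$, one for each stratum.
\item Overlay: Return the ensemble
\[
(j,z)\mapsto\bigl(\xi(j,z),\ \xi'(\sigma(j),\,z+\tau_j \bmod M/k)\bigr).
\]
\end{enumerate}
\end{definition}

Each slot of each input is used exactly once, so both marginals are preserved.
If the inputs have $r$ and $r'$ particles, the output has at most $r+r'+3k$ particles.
It can be formed in time $O(r+r'+k)$ by cutting, rearranging and scanning the two lists.

\begin{example}
Take $M=8$ and $k=2$, with particle lengths $(3,4,1)$ and $(5,3)$.
Figure \ref{fig} shows the two resampling matrices and one possible merge.
Entry $(i,i')$ of the merged matrix counts the slots that combine particle $i$ of $\xi$ with particle $i'$ of $\xi'$.
\end{example}

\begin{figure}[ht]
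\[
\underset{\text{stratified, }\xi}{\begin{pmatrix}3&0\\1&3\\0&1\end{pmatrix}}
\qquad
\underset{\text{stratified, }\xi'}{\begin{pmatrix}4&1\\0&3\end{pmatrix}}
\qquad
\underset{\text{one merge}}{\begin{pmatrix}1&2\\3&1\\1&0\end{pmatrix}}
\qquad
\underset{\text{expected merge}}{\frac18\begin{pmatrix}15&9\\20&12\\5&3\end{pmatrix}}
\]
\caption{A merge in which $\sigma$ exchanges the strata and both shifts are zero.}\label{fig}
\end{figure}

\begin{remark}
Joining point sets in random order is the idea of Owen's Latin supercube sampling \cite{owen}.
Stein \cite{stein} showed that such designs filter out additive effects in the Latin hypercube case.
Merging particle systems along a tree is the idea of divide-and-conquer Sequential Monte Carlo \cite{dac}.
The feature needed here is that Definition \ref{def:merge} keeps the marginals exact for particles of unequal length, however small $k$ is.
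\end{remark}

\subsection{The proposal distribution}\label{proposal}

The particles will follow a product distribution $Q$ on $\{0,1\}^n$.
Its construction starts from exponential tilting, a standard device in counting (see, e.g., \cite{bh}).
Let $n_0$ be the least power of two with $n_0\ge n$.

\begin{definition}[Proposal distribution]\label{def:proposal}\leavevmode
\begin{enumerate}
\item Tilting: For $\beta\ge0$, set $u_i=\beta a_i/T$ and $p_i=1/(1+e^{u_i})$.
Choose $\beta$ so that
\begin{equation}\label{beta}
1\le \beta-\sum_{i=1}^n u_ip_i\le2 .
\end{equation}
\item Rounding: Choose multiples $\bar p_1\ge\dots\ge\bar p_n$ of $1/n_0$ with
$p_i\le\bar p_i\le\min\{\frac12,\,p_i+\frac2n\}$.
\item Boosting: Group the items into classes by the value of $\lfloor\log_2(1/\bar p_i)\rfloor$.
Each class is an interval of indices.
Let $\kappa_i\in\{1,2,\dots\}$ be the position of $i$ in its class, and set
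\[
q_i=\max\bigl\{\bar p_i,\ 2^{-\lfloor\log_2\kappa_i\rfloor-1}\bigr\}.
\]
\end{enumerate}
Under $Q$, the coordinates $x_i$ are independent with means $q_i$.
The marginal of $Q$ on a set of items $I$ is written $Q_I$.
\end{definition}

Each $q_i$ is a multiple of $1/n_0$ in $[1/n_0,1/2]$.
The next example shows the purpose of the boosting step.

\begin{example}
Take one item of size $99$ and $n-1$ items of size $100$, with $T=100\lfloor\sqrt n\rfloor+99$.
The small item belongs to exactly half of the solutions.
Tilting selects it with probability of order $n^{-0.495}$, while boosting gives $q_1=1/2$.
\end{example}

Define
\[
f(x)=\frac{\mathbf 1\{x\in\Omega\}}{Z\,Q(x)},\qquad
D=\bigl\lceil 8\log(n+1)+4+2(1+\log n)\log_2n_0\bigr\rceil,\qquad
\rho=\frac1{600D^2}.
\]
The function $f$ is the density of the uniform distribution on $\Omega$ with respect to $Q$, so $\E_Qf=1$.
Note that $D=O(\log^2n)$ and $n\le e^D$.
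The following lemma, proved in the appendix, lists the properties of $Q$ that will be used.

\begin{lem}\label{lem:proposal}
The numbers $q_i$ can be computed in time $\Ot(n)$, and they satisfy:
\begin{enumerate}
\item[(a)] $f\le e^D$.
\item[(b)] For each $i$ there is a set $J_i\subseteq\{1,\dots,i\}$ with $|J_i|\,q_i\ge\frac14$ and $q_j\le2q_i$ for all $j\in J_i$.
\end{enumerate}
\end{lem}

\subsection{Overview of the algorithm}\label{overview}

Let $K$ be the least power of two with $K\ge4(D+2)/\rho$.
Set $N=\max\{n_0,K\}$ and $h=\log_2N$.
Let $m$ be the least power of two with
\begin{equation}\label{m}
m\ge\max\Bigl\{\frac8\rho,\ \frac{6300\,h}{\rho^2\eps^2N}\Bigr\},
\end{equation}
and use $M=Nm$ slots.
Then $K=O(\log^6n)$ and $M=\Ot(n+\eps^{-2})$.

\begin{definition}[Counting by matrix merging]\label{def:algorithm}\leavevmode
\begin{enumerate}
\item Placement: Assign the items to distinct leaves of a complete binary tree with $N$ leaves, uniformly at random.
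Call the $K$ subtrees with $N/K$ leaves \emph{blocks}, and let $I_b$ be the set of items in block $b$.
\item Initialization: At the leaf of item $i$, set $x_i=1$ on a cyclic interval of $q_iM$ slots with a uniform starting point,
and set $x_i=0$ elsewhere. An empty leaf carries the trivial ensemble on $\emptyset$.
\item Merging: Work upward within each block.
At a node of height $t\ge1$, merge the ensembles of the two children using $2^tm$ columns.
\item Estimation: Let $\hat\mu_b$ be the measure represented at the root of block $b$.
Set $\hat\mu=\hat\mu_1\otimes\dots\otimes\hat\mu_K$ and
\[
\hat Z=\sum_{x\in\Omega}\frac{\hat\mu(x)}{Q(x)}=Z\,\hat\mu(f).
\]
\end{enumerate}
All random choices are independent.
\end{definition}

The vectors $x\in\{0,1\}^I$ are never stored.
A particle records only its length, its load $\sum_{i\in I}a_ix_i$, and the number $1/Q_I(x)$.
In a merge, the loads add and the numbers $1/Q_I(x)$ multiply.
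By induction, a node of height $t$ has at most $2^t(3+3tm)$ particles.
There are at most $N/2^t$ such nodes, so steps 1--3 take time $O(Mh^2)$.

Each block ends with a list $L_b$ of at most $M$ pairs $(s,w)$.
Here $s$ is the load of a particle and $w=\text{length}/(M\,Q_{I_b}(x))$ is its weight.
In this notation,
\begin{equation}\label{Zhat}
\hat Z=\sum_{(s_1,w_1)\in L_1}\cdots\sum_{(s_K,w_K)\in L_K}w_1\cdots w_K\,\mathbf 1\{s_1+\dots+s_K\le T\}.
\end{equation}
This is a product-form estimator in the sense of \cite{kcj}.
It has too many terms to sum directly, but it is a weighted knapsack count with only $K$ variables.

\subsection{Variance and running time}\label{results}

The central estimate says that replacing $n$ variables by $K$ variables changes the count very little.

\begin{thm}\label{thm:variance}
For every knapsack instance, $\E\hat Z=Z$ and
\[
\Var\bigl[\hat Z/Z\bigr]\le\frac{35\,h}{\rho^2M}.
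\]
\end{thm}

Theorem \ref{thm:variance} is proved in Section \ref{analysis}.
The reduced problem can then be handled with known tools,
namely the branching program approximation in \cite{gkmsvv} and rejection sampling as in \cite{dyer}.
The appendix proves the following version.

\begin{prop}\label{prop:evaluate}
Given lists $L_1,\dots,L_K$ as above, set
\[
\Gamma=\sum_{b=1}^K\log\frac{\text{total weight in }L_b}{\text{least weight in }L_b},\qquad R=1+2K\Gamma .
\]
With probability at least $19/20$, the sum \eqref{Zhat} can be estimated with relative error at most $\eps/3$
in time $O\bigl(K(M+R^2+\eps^{-2})\log^2(MR)\bigr)$.
\end{prop}

Together, these results give the main theorem.

\begin{thm}\label{thm:main}
There is a randomized algorithm that, for every knapsack instance and every $0<\eps<1$,
runs in time $\Ot(n+\eps^{-2})$ and returns a number $\tilde Z$ with
\[
\Prob\bigl\{|\tilde Z-Z|\le\eps Z\bigr\}\ge\tfrac34 .
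\]
\end{thm}

\begin{proof}
First bound $\Gamma$.
Given the placement, each slot at the root of block $b$ has law $Q_{I_b}$, by Lemma \ref{lem:tree}(a) below.
Up to an additive constant, $\log(1/Q_{I_b}(x))$ equals $\sum_{i\in I_b}x_i\log\frac{1-q_i}{q_i}$.
This is a sum of at most $n$ independent terms in $[0,\log n_0]$.
Set
\[
\lambda=\log n_0\,\sqrt{\tfrac n2\log(40KM)} .
\]
Apply Hoeffding's inequality and a union bound over the $KM$ slots.
With probability at least $19/20$, all these sums are within $\lambda$ of their means, and then $\Gamma\le K(\log M+2\lambda)$.

If this bound on $\Gamma$ fails, the algorithm stops and returns $0$.
Otherwise $R=\Ot(\sqrt n)$, and it applies Proposition \ref{prop:evaluate} in time $\Ot(n+\eps^{-2})$.
By Theorem \ref{thm:variance}, \eqref{m} and Chebyshev's inequality, $|\hat Z/Z-1|\le\eps/3$ with probability at least $19/20$.
Hence, with probability at least $17/20$, the relative error of the output is at most $(1+\eps/3)^2-1\le7\eps/9$.
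The remaining margins absorb the rounding errors of Section \ref{precision}.
\end{proof}

\begin{remark}
The median of $O(\log(1/\delta))$ independent runs has failure probability at most $\delta$.
For a lower bound, compare an unsorted input in which no item fits ($Z=1$)
with one in which a single item at a random position fits ($Z=2$).
Distinguishing them requires reading a constant fraction of the input.
So Theorem \ref{thm:main} is optimal up to logarithmic factors for $n^{-1/2}\le\eps\le1/4$.
\end{remark}

\section{Analysis of counting error}\label{analysis}

This section proves Theorem \ref{thm:variance}.
Section \ref{one} bounds the error from one merge, and Section \ref{tree} follows the errors through the tree.
Section \ref{smooth} bounds the interactions in the density $f$.
Section \ref{combine} combines these estimates.

The analysis uses the orthonormal basis of $L^2(Q)$ given by
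\[
\chi_S(x)=\prod_{i\in S}\chi_i(x),\qquad \chi_i(x)=\frac{x_i-q_i}{\sqrt{q_i(1-q_i)}},\qquad S\subseteq\{1,\dots,n\}.
\]
Write $f=\sum_S\hat f(S)\chi_S$.
Then $\hat f(\emptyset)=1$, and Lemma \ref{lem:proposal}(a) gives
\begin{equation}\label{parseval}
\sum_S\hat f(S)^2=\E_Qf^2\le e^D .
\end{equation}

\subsection{Error from one merge}\label{one}

For a function $g$ on the slots, let $\langle g\rangle$ denote its average.

\begin{lem}\label{lem:merge}
Let $g$ and $g'$ be real functions on the slots, and let $k\ge2$. In the notation of Definition \ref{def:merge}, set
\[
Y=\frac1M\sum_{j,z}g(j,z)\,g'(\sigma(j),\,z+\tau_j\bmod M/k).
\]
Then $\E Y=\langle g\rangle\langle g'\rangle$ and $\Var Y\le\frac2k\langle g^2\rangle\langle g'^2\rangle$.
\end{lem}

\begin{proof}
Each slot is used once, so centering $g$ and $g'$ subtracts the constant $\langle g\rangle\langle g'\rangle$ from $Y$.
Centering does not increase $\langle g^2\rangle$ or $\langle g'^2\rangle$.
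Thus, assume $\langle g\rangle=\langle g'\rangle=0$.

Let $g_j$ and $v_j$ be the mean and variance of $g$ on stratum $j$.
Set $\alpha=\frac1k\sum_jg_j^2$ and $v=\frac1k\sum_jv_j$, so that $\langle g^2\rangle=\alpha+v$.
Use primes for the same quantities formed from $g'$.
Averaging over the shifts gives $\E[Y\mid\sigma]=\frac1k\sum_jg_jg'_{\sigma(j)}$.
This has mean zero.
Its variance is $\alpha\alpha'/(k-1)$, because $\E[g'_{\sigma(j)}g'_{\sigma(l)}]=-\alpha'/(k-1)$ for $j\ne l$.

Given $\sigma$, the strata contribute independently to $Y$.
By the Cauchy--Schwarz inequality, the contribution of stratum $j$ differs from its mean by at most $\frac1k(v_jv'_{\sigma(j)})^{1/2}$.
Hence $\E\Var[Y\mid\sigma]\le vv'/k$, and
\[
\Var Y\le\frac{\alpha\alpha'}{k-1}+\frac{vv'}k\le\frac2k(\alpha+v)(\alpha'+v').\qedhere
\]
\end{proof}

\subsection{Error from the whole tree}\label{tree}

By Lemma \ref{lem:merge}, a merge at height $t$ has error of order $1/(2^tm)$.
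Two given items first meet at height $t$ with probability of order $2^t/N$.
The product is of order $1/M$ at every height, which explains the choice of $2^tm$ columns.

\begin{lem}\label{lem:tree}\leavevmode
\begin{enumerate}
\item[(a)] Given the placement, each slot at a node with item set $I$ has law $Q_I$.
\item[(b)] $\E[\hat\mu(\chi_S)\,\hat\mu(\chi_{S'})]=0$ whenever $S\ne S'$.
\item[(c)] If $|S|=1$, then $\hat\mu(\chi_S)=0$. If $|S|\ge2$, then
\[
\E\bigl[\hat\mu(\chi_S)^2\bigr]\le\frac{2h}M\,|S|\,\Bigl(\frac\rho2\Bigr)^{\min\{|S|-2,\,D\}} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Condition on the placement and on all permutations and shifts used in merging.
Each slot of a node then reads one fixed slot of each leaf below it.
The starting points at the leaves are still independent and uniform, which proves (a).
For (b), choose an item $i$ that lies in exactly one of $S$ and $S'$, and expand the product as an average over slots.
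Every term has exactly one factor that depends on the leaf of $i$, and that factor has mean zero.

The first claim of (c) holds because exactly $q_iM$ slots have $x_i=1$ at every stage.
For the second claim, condition on the placement only.
Let $\hat\mu_v$ be the measure represented at a node $v$.
For a nonempty set $S$ of items below $v$, let $c_v(S)$ be the conditional expectation of $\hat\mu_v(\chi_S)^2$.
At a leaf, $c_v(S)=0$.
Now let $v$ have height $t\ge1$ and children $v'$ and $v''$, and set $\delta_t=2^{1-t}/m$.
If $S$ lies below a single child, say $v'$, then $c_v(S)=c_{v'}(S)$, since merging preserves marginals.
Otherwise $S$ splits into nonempty parts $S'$ and $S''$.
The two children are independent, and $\E\hat\mu_{v'}(\chi_{S'}^2)=\E\hat\mu_{v''}(\chi_{S''}^2)=1$ by (a).
Lemma \ref{lem:merge} therefore gives
\begin{equation}\label{recursion}
c_v(S)\le c_{v'}(S')\,c_{v''}(S'')+\delta_t .
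\end{equation}

Two bounds follow by induction on the height.
Since $\delta_t\le1/m$ and $m\ge4$,
\begin{equation}\label{crude}
c_v(S)\le2/m .
\end{equation}
Next fix $i\in S$, and let $t(i,j)$ be the height of the lowest common ancestor of items $i$ and $j$ in the full tree.
In \eqref{recursion}, bound the factor that does not involve $i$ by $1$. This gives
\begin{equation}\label{fine}
c_v(S)\le\sum_{j\in S\setminus\{i\}}\delta_{t(i,j)} .
\end{equation}

Now take any set $S$ with $|S|\ge2$, fix $i\in S$, and let $H$ be the number of blocks that meet $S$.
Given the placement, the blocks are independent.
Use \eqref{fine} for the block of $i$ and \eqref{crude} for the other $H-1$ blocks. Then
\begin{equation}\label{product}
\E\bigl[\hat\mu(\chi_S)^2\bigr]\le\sum_{j\in S\setminus\{i\}}\E\bigl[\delta_{t(i,j)}\,(2/m)^{H-1}\bigr].
\end{equation}
To bound one term, reveal the leaves of $i$ and $j$.
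Then reveal the leaves of $\min\{|S|-2,D\}$ further items of $S$, one at a time.
At each step, at most $D+2$ blocks contain a revealed item, and these blocks have fewer free leaves than the others.
So the next item lands in one of them with conditional probability at most $(D+2)/K$.
Otherwise it opens a new block and contributes a factor $2/m$.
Each step thus contributes a factor with conditional mean at most
\[
\frac2m+\frac{D+2}K\le\frac\rho2 .
\]
Finally,
\[
\E\,\delta_{t(i,j)}=\sum_{t=1}^h\frac{2^{t-1}}{N-1}\cdot\frac{2^{1-t}}m\le\frac{2h}M .
\]
Substituting these bounds into \eqref{product} proves (c).
\end{proof}

\subsection{Interactions in the knapsack density}\label{smooth}

Lemma \ref{lem:tree} is useful only if $f$ has moderate weight on small sets $S$.
Bounds of this kind are called level-$d$ inequalities.
For strongly biased product measures, they need a hypothesis that limits the influence of a few coordinates \cite{kllm}.
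Here that hypothesis is supplied by the ordering of the items together with the boosting step.
The first step adapts the entropy proof of the level-one inequality in \cite{imr}.

Call a set of items $A$ \emph{thin} if $|J_i\cap A|\le\frac12|J_i|+D$ for every $i$,
where the sets $J_i$ come from Lemma \ref{lem:proposal}(b).

\begin{lem}\label{lem:levelone}
Let $A$ be thin and let $B$ be its complement.
Let $\nu$ be the uniform distribution on a nonempty set $\{y\in\{0,1\}^B:\sum_{i\in B}a_iy_i\le T'\}$, with coordinate means $\nu_i$.
If the relative entropy of $\nu$ with respect to $Q_B$ is at most $\Delta$, then
\[
\sum_{i\in B}\frac{(\nu_i-q_i)^2}{q_i(1-q_i)}\le256\Delta^2+32D\Delta .
\]
\end{lem}

\begin{proof}
Let $\kl(p,q)$ be the relative entropy between Bernoulli laws with means $p$ and $q$.
Since $Q_B$ is a product measure, $\sum_{i\in B}\kl(\nu_i,q_i)\le\Delta$.
Since $\partial_p^2\kl(p,q)\ge1/p$, Taylor's theorem gives
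\begin{equation}\label{kl}
\kl(p,q)\ge\frac{(p-q)^2}{2\max\{p,q\}} .
\end{equation}

If $j<i$ are in $B$, then $a_j\le a_i$.
Exchanging the two items maps the solutions with $(y_j,y_i)=(0,1)$ injectively to solutions with $(y_j,y_i)=(1,0)$.
Hence $\nu_j\ge\nu_i$.

Suppose $\nu_i\ge4q_i$.
Every $j\in J_i\cap B$ then has $\nu_j\ge\nu_i\ge2q_j$, so $\kl(\nu_j,q_j)\ge\nu_j/8\ge\nu_i/8$ by \eqref{kl}.
It follows that
\[
\Delta\ge\Bigl(\frac{|J_i|}2-D\Bigr)\frac{\nu_i}8\ge\frac{\nu_i}{64q_i}-\frac D8 .
\]
Therefore $\max\{\nu_i,q_i\}/q_i\le64\Delta+8D$, and this also holds when $\nu_i<4q_i$.
By \eqref{kl} and $q_i\le\frac12$,
\[
\frac{(\nu_i-q_i)^2}{q_i(1-q_i)}\le4(64\Delta+8D)\kl(\nu_i,q_i).
\]
Summing over $i\in B$ completes the proof.
\end{proof}

Fixing some coordinates of a knapsack problem leaves another knapsack problem.
This allows Lemma \ref{lem:levelone} to control interactions of all orders.

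\begin{lem}\label{lem:smooth}
$\sum_S\rho^{|S|}\hat f(S)^2\le e$.
\end{lem}

\begin{proof}
For $0\le\theta\le\rho$, set $\Psi(\theta)=\sum_S\theta^{|S|}\hat f(S)^2$, so that $\Psi(\theta)\ge\Psi(0)=1$.
Let $A$ contain each item independently with probability $\theta$. Define
\[
f_A=\E_Q[f\mid x_A],\qquad V_A=\sum_{i\notin A}\bigl(\E_Q[f\chi_i\mid x_A]\bigr)^2 .
\]
By orthonormality, $\E_Qf_A^2$ is the sum of $\hat f(S)^2$ over $S\subseteq A$,
and $\E_QV_A$ is the sum of $\hat f(S)^2$ over sets with $|S\setminus A|=1$.
Averaging over $A$ gives
\begin{equation}\label{identities}
\E_A\E_Qf_A^2=\Psi(\theta),\qquad \E_A\E_QV_A=(1-\theta)\Psi'(\theta).
\end{equation}

Suppose $A$ is thin, and fix $x_A$. If $f_A=0$, then $V_A=0$.
Otherwise, condition the uniform distribution on $\Omega$ on the value $x_A$.
The result is a distribution $\nu$ as in Lemma \ref{lem:levelone}, with density $f/f_A\le e^D/f_A$ with respect to $Q_B$.
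The lemma applies with $\Delta=D-\log f_A$, and gives
\[
V_A=f_A^2\sum_{i\notin A}\frac{(\nu_i-q_i)^2}{q_i(1-q_i)}\le256(f_A\Delta)^2+32Df_A\,(f_A\Delta).
\]
If $f_A\ge1$, then $f_A\Delta\le Df_A$.
If $f_A<1$, then $f_A\Delta\le Df_A+1-f_A\le D$.
In both cases, $V_A\le288D^2(1+f_A^2)$.

The probability that $A$ is not thin is at most
\[
\sum_{i=1}^n2^{|J_i|}\theta^{|J_i|/2+D}\le n\theta^D\le e^{-D},
\]
because $\theta\le e^{-2}$ and $n\le e^D$.
For such sets $A$, \eqref{parseval} still gives $\E_QV_A\le e^D$.
Combining the two cases in \eqref{identities},
\[
(1-\theta)\Psi'(\theta)\le288D^2\bigl(1+\Psi(\theta)\bigr)+1\le577D^2\,\Psi(\theta).
\]
Since $\theta\le1/600$, this gives $\Psi'\le600D^2\Psi=\Psi/\rho$ on $[0,\rho]$. Hence $\Psi(\rho)\le e$.
\end{proof}

\subsection{The variance bound}\label{combine}

\begin{proof}[Proof of Theorem \ref{thm:variance}]
Write $\hat Z/Z=\hat\mu(f)=1+\sum_{S\ne\emptyset}\hat f(S)\hat\mu(\chi_S)$.
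Lemma \ref{lem:tree}(b) with $S'=\emptyset$ shows that $\E\hat Z=Z$.
Parts (b) and (c) give
\[
\Var\bigl[\hat Z/Z\bigr]\le\frac{2h}M\sum_{|S|\ge2}\hat f(S)^2\,|S|\,\Bigl(\frac\rho2\Bigr)^{\min\{|S|-2,\,D\}} .
\]
By Lemma \ref{lem:smooth}, $\sum_{|S|=d}\hat f(S)^2\le e\rho^{-d}$.
The sets with $|S|\le D+2$ therefore contribute at most
\[
e\rho^{-2}\sum_{d\ge2}d\,2^{2-d}=6e\rho^{-2}
\]
to the sum.
By \eqref{parseval}, the larger sets contribute at most $e^Dn(\rho/2)^D\le1$.
Since $2(6e+1)<35$, the theorem follows.
\end{proof}

\section{Conclusion}

Knapsack solutions can be counted with relative error $\eps$ in time $\Ot(n+\eps^{-2})$.
In particular, near-linear time is enough for relative error $n^{-1/2}$.
The proof rests on two observations:
\begin{enumerate}
\item A sparse random matrix with exact row and column sums can replace a product of two distributions.
Along a random tree, the number of columns at each node need only be proportional to the size of that node.
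This part of the argument does not use the knapsack constraint.
\item After tilting and a small boost, the knapsack density has weight at most $e(600D^2)^d$ on interactions of order $d$.
This part uses the fact that a smaller item can always replace a larger one.
\end{enumerate}

The result has limits.
The powers of the logarithm are large, so the algorithm is not practical as stated.
When $\eps$ is well below $n^{-3}$, the deterministic bound $\Ot(n^3\eps^{-1})$ of \cite{gkmsvv} remains better.
Whether a deterministic algorithm can run in near-linear time is not addressed here.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:proposal}}

\paragraph{Computation.}
Let $\varphi(\beta)=\beta-\sum_iu_ip_i$.
On $[0,\infty)$, the function $u/(1+e^u)$ and its derivative are bounded by $1$ in absolute value.
Since $a_i\le T$, it follows that $\varphi$ is $(n+1)$-Lipschitz, with $\varphi(0)=0$ and $\varphi(n+2)\ge2$.
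Run bisection on $[0,n+2]$, evaluating $\varphi$ to within $1/8$, and stop when the computed value is within $1/4$ of $3/2$.
Until then, the true values at the endpoints differ by at least $1/4$.
So the search stops after $O(\log n)$ steps, at a point satisfying \eqref{beta}.

To obtain $\bar p_i$, compute an upper bound for $p_i$ with error at most $1/n$.
Round it up to a multiple of $1/n_0$ and cap it at $1/2$.
Then take running minima, which is valid because $p_i$ is nonincreasing in $i$.
All of this uses $O(\log n)$ bits of precision and time $\Ot(n)$.

\paragraph{Part (a).}
Let $P$ be the product distribution with means $p_i$, so that $P(x)=C_\beta e^{-u\cdot x}$ for a constant $C_\beta$.
Note that $\Omega=\{u\cdot x\le\beta\}$.
Set $\Lambda=\log(4n(n+1)^2)\ge3$, and consider the window
\[
\mathcal W=\{x:\beta-\Lambda\le u\cdot x\le\beta\}\subseteq\Omega .
\]

Let $X$ and $X'$ be independent with law $P$.
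The mean of $u\cdot X$ lies in $[\beta-2,\beta-1]$, and its variance is at most $\sum_iu_i^2e^{-u_i}\le n$.
By Cantelli's inequality, the events $\{u\cdot X\le\beta\}$ and $\{u\cdot X'\ge\beta-3\}$ each have probability at least $1/(n+1)$.
The probability that $X$ or $X'$ contains an item with $u_i>\Lambda$ is at most $2ne^{-\Lambda}=\frac12(n+1)^{-2}$.
So, with probability at least $\frac12(n+1)^{-2}$, both events occur and neither vector contains such an item.

On this event, change $X$ into $X'$ one coordinate at a time, in a fixed order.
Each step changes $u\cdot x$ by at most $\Lambda$.
Hence the first vector along the way with $u\cdot x\ge\beta-\Lambda$ lies in $\mathcal W$.
Unconditionally, each of the $n+1$ vectors has law $P$. A union bound gives
\[
\frac1{2(n+1)^3}\le P(\mathcal W)\le Z\,C_\beta e^{\Lambda-\beta}.
\]
Every $x\in\Omega$ has $P(x)\ge C_\beta e^{-\beta}$, and therefore
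\[
\frac1{Z\,P(x)}\le2(n+1)^3e^\Lambda=8n(n+1)^5\le(n+1)^8 .
\]

It remains to compare $P$ with $Q$.
There are at most $\log_2n_0$ classes, and $q_i\le\bar p_i+1/\kappa_i$. Thus
\[
\sum_i(q_i-p_i)\le2+(1+\log n)\log_2n_0 .
\]
Since $p_i\le q_i\le\frac12$,
\[
\frac{P(x)}{Q(x)}\le\prod_i\frac{1-p_i}{1-q_i}\le\exp\Bigl(2\sum_i(q_i-p_i)\Bigr).
\]
Multiplying the bounds on $1/(ZP)$ and $P/Q$ gives $f\le e^D$.

\paragraph{Part (b).}
Let $J_i$ consist of the items $j$ in the class of $i$ with $\kappa_i/2\le\kappa_j\le\kappa_i$.
Then $|J_i|\ge\kappa_i/2$ and $q_i\ge1/(2\kappa_i)$.
For $j\in J_i$, both terms in the maximum that defines $q_j$ are at most twice the corresponding terms for $i$. \qed

\subsection{Proof of Proposition \ref{prop:evaluate}}

Sort each list by load, and build a balanced tree of partial sums over its weights.
For any interval of loads, this gives the total weight, or a random entry drawn in proportion to weight, in time $O(\log M)$.

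\paragraph{Rounded capacities.}
Define nondecreasing step functions on $\mathbb Z\cup\{\infty\}$, starting from $F_0(y)=\mathbf 1\{y\ge0\}$.
Given $F_{b-1}$, set
\[
G_b(y)=\sum_{(s,w)\in L_b}w\,F_{b-1}(y-s).
\]
The first \emph{breakpoint} is the least integer where $G_b>0$.
After a breakpoint $y$, the next one is the least integer where $G_b$ exceeds $(1+1/K)G_b(y)$, if there is one.
Below the first breakpoint, set $U_b(y)=y$.
For other $y$, let $U_b(y)$ be one less than the least breakpoint greater than $y$, or $\infty$ if there is none.
Set $F_b=G_b\circ U_b$. Then
\[
U_b(y)\ge y,\qquad G_b\le F_b\le(1+1/K)\,G_b .
\]
Induction on $b$ gives $\hat Z\le F_K(T)\le(1+1/K)^K\hat Z\le e\hat Z$.

The positive values of $G_b$ lie between the product of the least weights and the product of the total weights of $L_1,\dots,L_b$.
Hence there are at most $1+\Gamma/\log(1+1/K)\le R$ breakpoints, and $F_b$ changes value only at these points.

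\paragraph{Finding the breakpoints.}
One value of $G_b$ takes at most $R$ interval sums, so it costs $O(R\log M)$.
The function $G_b$ can jump only at a point $s+y$, where $s$ is a load in $L_b$ and $y$ is a jump of $F_{b-1}$.
These candidates form at most $R$ sorted sequences, which need not be written out.

To find the least candidate where $G_b$ exceeds a threshold, keep an interval of surviving candidates in each sequence, as in selection from sorted columns \cite{fredjohn}.
Take the middle candidate of each interval, and weight it by the number of survivors in that interval.
Evaluating $G_b$ at the weighted median decides at least a quarter of the survivors.
So one breakpoint costs $O(R\log^2(MR))$, and all breakpoints together cost $O(KR^2\log^2(MR))$.

\paragraph{Sampling.}
If $F_K(T)=0$, return $0$. Otherwise set $y_K=T$.
For $b=K,\dots,1$, draw $(s_b,w_b)\in L_b$ with probability
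\[
\frac{w_b\,F_{b-1}\bigl(U_b(y_b)-s_b\bigr)}{F_b(y_b)},
\]
and set $y_{b-1}=U_b(y_b)-s_b$.
The product of these probabilities telescopes to $w_1\cdots w_KF_0(y_0)/F_K(T)$.
Since $y_0\ge T-\sum_bs_b$, every tuple with $\sum_bs_b\le T$ has $F_0(y_0)=1$. Therefore
\[
\Prob\Bigl\{\sum_bs_b\le T\Bigr\}=\frac{\hat Z}{F_K(T)}\ge\frac1e .
\]
Draw $\lceil500\eps^{-2}\rceil$ independent tuples, and return $F_K(T)$ times the fraction with $\sum_bs_b\le T$.
By Chebyshev's inequality, the relative error exceeds $\eps/3$ with probability at most $9e/500<1/20$.

During sampling, $U_b(y_b)$ takes at most $R$ values.
For each value, the factor $F_{b-1}(U_b(y_b)-s)$ is constant on each of at most $R+1$ intervals of loads.
Tabulate the cumulative probabilities of these intervals in advance, at total cost $O(KR^2\log M)$.
A draw then selects an interval by binary search and an entry within that interval.
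Each tuple costs $O(K\log(MR))$, which gives the stated running time. \qed

\subsection{Finite precision}\label{precision}

Lengths, loads and capacities are integers, and they are handled exactly.
The $q_i$ are exact multiples of $1/n_0$.
Store all weights in floating point.
Their logarithms are polynomially bounded in $n/\eps$, so $O(\log(n/\eps))$ exponent bits suffice.
Every weight, interval sum and value of $F_b$ or $G_b$ is formed from nonnegative numbers without subtraction,
and each of its terms passes through polynomially many roundings.
For any constant $C$, a mantissa of $O(\log(n/\eps))$ bits therefore makes all relative errors at most $\vartheta=(\eps/n)^C$.

These errors have three effects.
First, the weights in \eqref{Zhat} are perturbed, which changes $\hat Z$ by a factor $1+O(K\vartheta)$.
Second, each comparison in the search for a breakpoint is correct up to a factor $1+O(\vartheta)$, and comparisons with zero are exact.
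So there are still $O(R)$ breakpoints, and $F_K(T)\le e(1+O(K\vartheta))\hat Z$.
The sampling identity holds for whichever breakpoints are found.
Third, each random choice, including each step in drawing a permutation, is made with total variation error $O(\vartheta)$ times a fixed polynomial in $n/\eps$.
There are $\Ot(n+\eps^{-2})$ such choices.
For a large enough constant $C$, the combined effects fit within the margins left in the proof of Theorem \ref{thm:main}.

\end{document}
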